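\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb{N}}
\newcommand{\NN}{{\N^{\N}}}
\newcommand{\roth}{{[\N]^{\aleph_0}}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sbst}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\x}{\times}
\newcommand{\cat}{{}^\frown}
\newcommand{\cov}{\mathsf{cov}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Combinatorial ranks and Michael spaces]{Combinatorial ranks on sets of
reals and the Michael Space Problem}
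\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Michael space is a Lindel\"of space whose product with the irrationals is
not Lindel\"of. Such spaces exist under a variety of set theoretic hypotheses,
and a classical problem asks whether ZFC alone provides one. Translating the
problem into the combinatorics of $\sigma$-compact families of sets of natural
numbers, we show that the answer is negative: It is consistent that there are
no Michael spaces. In particular, a productively Lindel\"of set of reals need
not have Menger's property.
\end{abstract}

\maketitle

\section{Introduction and basic facts}

No separation axioms are imposed on the spaces in this paper. The space of
irrational numbers is identified with the Baire space $\NN$, and with the
subspace $\roth$ of the Cantor space $P(\N)$ consisting of the infinite sets.
The cardinal characteristics we mention are defined in \cite{Blass}.

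\subsection{Products with the irrationals}
A space is \emph{productively Lindel\"of} if its product with every Lindel\"of
space is Lindel\"of. All $\sigma$-compact spaces have this property. The first
test case beyond them is $\NN$, and a \emph{Michael space} is a Lindel\"of space
$X$ such that $X\x\NN$ is not Lindel\"of. Michael constructed one, using the
Continuum Hypothesis, in 1963 \cite{Mic63}; see also \cite{Mic71}.

\begin{prob}[The Michael Space Problem]
Is there, in ZFC, a Michael space?
\end{prob}

Michael spaces exist if $\fb=\aleph_1$ (Lawrence \cite{Law}), under Martin's
Axiom (Alster \cite{Als}), and more generally if $\fd=\cov(\cM)$ (Moore
\cite{Moore}). Mart\'{\i}nez-Celis \cite{MC} obtained one from a selective
ultrafilter and $\max\{\fb,\fg\}=\fd$. The problem is also a question about
selective covering properties: Repov\v{s} and Zdomskyy \cite{RZ} proved that if
there is a Michael space, then every productively Lindel\"of space has Menger's
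property. As far as we know, no model without Michael spaces has been
available. We provide one.

\begin{thm}\label{main}
It is consistent, relative to ZFC, that $X\x\NN$ is Lindel\"of for every
Lindel\"of space $X$.
\end{thm}

Thus, the existence of a Michael space is independent of ZFC.

\subsection{Combinatorial ranks}
We use the notation of Tsaban and Zdomskyy \cite{TZ}. For $y\in\roth$ and an
increasing $h\in\NN$, let
$$y/h=\{n : y\cap[h(n),h(n+1))\neq\emptyset\}.$$
Then $(y/h)/g=y/(h\circ g)$. If $K\sbst\roth$ is $\sigma$-compact, then so is
$\{y : y/h\in K\}$. We say that $h$ is a \emph{slalom} for $y$ if $y/h$ is
cofinite. The sets having a given slalom form a $\sigma$-compact family, and
every subset of $\roth$ of cardinality less than $\fb$ is contained in such a
family.

The following definition and lemma are a version of Moore's translation of the
problem into Michael sequences \cite{Moore}.

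\begin{defn}
A \emph{Michael rank} is a function $\rho:\roth\to\omega_2$, with unbounded
range, having the following property. If $K\sbst\roth$ is $\sigma$-compact,
$\delta\le\omega_2$ has uncountable cofinality, and $\rho[K]\sbst\delta$, then
$\rho[K]$ is bounded in $\delta$.
\end{defn}

\begin{lem}\label{dict}
Assume that $\fb=\fc=\aleph_2$. If there is a Michael space, then there is a
Michael rank.
\end{lem}
\begin{proof}
Let $X$ be Lindel\"of, and fix an open cover of $X\x\roth$ with no countable
subcover. Recall that $X\x K$ is Lindel\"of whenever $K$ is $\sigma$-compact.
Covering each $X\x\{y\}$ separately, we may assume that the cover is
$\{U_\xi:\xi<\omega_2\}$, possibly with repetitions. Define
$$\rho(y)=\min\Big\{\xi : X\x\{y\}\sbst\bigcup_{\eta<\xi}U_\eta\Big\}.$$
If $\rho[K]\sbst\delta$, then countably many of the sets $U_\eta$,
$\eta<\delta$, cover $X\x K$. This gives the required property of
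$\sigma$-compact sets.

If the range of $\rho$ is bounded, then there is a subcover
$\{W_\xi:\xi<\omega_1\}$. For each $\xi<\omega_1$, choose $y_\xi$ such that
$X\x\{y_\xi\}\not\sbst\bigcup_{\eta<\xi}W_\eta$. As $\fb>\aleph_1$, all sets
$y_\xi$ belong to one $\sigma$-compact $K$. But then $X\x K$ is not
Lindel\"of, a contradiction.
\end{proof}

\subsection{Two generic $\sigma$-compact sets}
In \cite{TZ}, covering properties are compared by using the maps
$y\mapsto y/h$ to bring a family of sets to a normal form, which is supplied
there by semifilter trichotomy. We treat Michael ranks in a similar way. The
normal form will be the following one.

\begin{defn}
A family $Z\sbst\roth$ is \emph{thick} if for each increasing $f\in\NN$ there is
$z\in Z$ such that $[k,f(k))\sbst z$ for infinitely many $k$.
\end{defn}

This is the largeness requirement in the notion of a groupwise dense family, due
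to Blass and Laflamme \cite{BL}.

An extension $W$ of a model $V$ has the \emph{Laver property} over $V$ if for
each $s\in\NN\cap W$ which is pointwise bounded by a function in $V$, there is a
sequence $\Sigma\in V$ such that $s(n)\in\Sigma(n)$ and $|\Sigma(n)|\le 2^n$ for
all $n$. A poset has the Laver property if its generic extensions do.

In each of the next two theorems, $V$ is the ground model, $G$ is a generic
filter, and $W$ is any extension of $V[G]$ having the Laver property over
$V[G]$. The set $K$ is coded in $V[G]$ and is interpreted in $W$.

\begin{thm}\label{first}
There is a proper poset $\bbP_1$ of cardinality at most $\fc$, with the Laver
property, which adds a $\sigma$-compact $K\sbst\roth$ such that:
\begin{enumerate}
\item $\roth\cap V\sbst K$.
\item For each $y\in K$ there is an increasing $h\in V$ such that, for every
increasing $f\in V$, we have $[k,f(k))\sbst y/h$ for infinitely many $k$.
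\end{enumerate}
\end{thm}

\begin{thm}\label{second}
There is a proper poset $\bbP_2$ of cardinality at most $\fc$, with the Laver
property, which adds a $\sigma$-compact $K\sbst\roth$ such that:
\begin{enumerate}
\item $K$ intersects every $Z\in V$ which is thick in $V$.
\item Every $y\in K$ has a slalom in $V$.
\end{enumerate}
\end{thm}

We will iterate these two posets. The first one guarantees that for each
Michael rank $\rho$ there is $h$ such that all families
$\{y/h:\rho(y)\ge\xi\}$ are thick. The second one shows that no Michael rank is
of this form. A reader willing to assume Theorems \ref{first} and \ref{second}
may go directly to Section \ref{model}.

Our posets consist of trees with norms, in the general style of Ros\l{}anowski
and Shelah \cite{RS}. The rank and fusion arguments of the next two sections go
back to Laver \cite{Laver}. The new ingredients are the two kinds of successor
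sets, in Sections \ref{slots} and \ref{tracks}, and their joint use.

\section{Warm up: Three lemmas on trees in ZFC}

A \emph{coloring} always has finitely many colors.

\begin{defn}
A family $\cH$ of nonempty countable sets \emph{admits thinning} if the
following holds. For each $B\in\cH$, all colorings $c_0,c_1,\dots$ of $B$, and
each $w:\N\to\N\sm\{0\}$ tending to infinity, there is $B'\in\cH$ with
$B'\sbst B$, on which each $c_m$ takes at most $w(m)$ values.
\end{defn}

In particular, any single coloring can be made constant on a member of $\cH$.

\begin{rem}\label{bounds}
To obtain the conclusion for all $w$, it suffices to obtain it for some bounds
$M(m)$, with $M(0)=1$, which do not depend on the colorings. Indeed, we may
assume that $M$ is increasing. Apply the assumption to the product colorings
$c'_j=(c_m : w(m)<M(j+1))$. If $M(j)\le w(m)<M(j+1)$, then $c_m$ takes at most
$M(j)\le w(m)$ values.
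\end{rem}

For example, the countably infinite sets admit thinning: Choose distinct
$b_0,b_1,\ldots\in B$ such that, for each $m$, the color $c_m(b_j)$ is the same
for all $j\ge m$.

Our trees are countable, consist of finite sequences, and have no maximal nodes.
Each tree comes with a \emph{stem}, a node comparable with all others, and we
consider only the nodes extending the stem. For $t\in T$, let $T_t$ be the tree
of all nodes of $T$ comparable with $t$, with stem $t$. The \emph{successor set}
of $t$ is the set of its immediate successors.

In the next two lemmas, $T$ is a tree, and the successor set of each $t\in T$
belongs to a given family $\cH_t$ which admits thinning. A subtree of $T$ with
the same stem is \emph{large} if the successor set of each of its nodes $t$
still belongs to $\cH_t$.

\begin{lem}\label{dich}
For each set $A$ of nodes, there is a large subtree $S$ of $T$ such that either
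every branch of $S$ meets $A$, or $S\cap A=\emptyset$.
\end{lem}
\begin{proof}
Call $t$ \emph{good} if $T_t$ has a large subtree all of whose branches meet $A$
at or above $t$. If the stem is good, we are done. If $t$ is not good, then
$t\notin A$, and no member of $\cH_t$ consists of good successors of $t$. Thus,
some member of $\cH_t$ consists of successors which are not good. Starting from
the stem, we obtain a large subtree with no good nodes.
\end{proof}

A coloring of the branches of $T$ is \emph{continuous} if the color of each
branch is determined by one of its nodes.

\begin{lem}\label{thin}
Let $c_0,c_1,\dots$ be continuous colorings of the branches of $T$, and let
$w:\N\to\N\sm\{0\}$ tend to infinity. There is a large subtree on whose branches
each $c_m$ takes at most $w(m)$ values.
\end{lem}
\begin{proof}
Consider first a single coloring, and a color $i$. Apply Lemma \ref{dich} to the
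set of nodes which determine the color to be $i$. Either the coloring becomes
constant, or the color $i$ disappears. It follows that finitely many continuous
colorings can be made constant on a large subtree. The same applies above any
node.

Number the nodes of $T$ by distinct positive integers $m(t)$, increasing along
branches, with the stem numbered $1$. Make $c_0$ constant. Then go through the
surviving nodes $t$, level by level, and do the following. Above each successor
$u$ of $t$, make all colorings $c_m$ with $m<m(u)$ constant, and let $d_m(u)$ be
the constant values. For $m\ge m(u)$, let $d_m(u)$ be a default color. Now thin
out the successor set of $t$ so that each $d_m$ takes at most $m+1$ values on it.

Every successor set is changed only finitely many times, so the resulting tree
is large. Let $b$ be a branch of this tree, and $m\ge1$. If $t$ is the last node
of $b$ with $m(t)\le m$ and $u$ is the next one, then $c_m(b)=d_m(u)$. There are
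at most $m$ possibilities for $t$, and thus $c_m$ takes at most $m(m+1)$ values.
The regrouping in Remark \ref{bounds} completes the proof.
\end{proof}

\begin{defn}
A \emph{slot} starting at $a$ is a finite sequence $a=p_0<p_1<\dots<p_k$ of
natural numbers, with $k\ge1$. Let $B$ be a set of slots starting at $a$.
\begin{enumerate}
\item $B$ is \emph{free} if there is a tree of increasing sequences, with stem
$(a)$ and all successor sets infinite, each of whose branches meets $B$
infinitely often.
\item $B$ is \emph{rigid} if it is an infinite set of initial segments of a
single infinite sequence.
\end{enumerate}
\end{defn}

Every free set contains a rigid one. The rigid sets admit thinning, since an
infinite subset of a rigid set is rigid.

\begin{lem}\label{free}
The free sets of slots starting at $a$ admit thinning.
\end{lem}
\begin{proof}
Let $T$ witness that $B$ is free. Here a subtree is large if its successor sets
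are infinite. We first show that if $B=B_0\cup B_1$, then for some $i$ there is
a large subtree all of whose branches meet $B_i$ infinitely often.

Let $A$ be the set of nodes $t$ such that $T_t$ has a large subtree all of whose
branches meet $B_1$ infinitely often. Take $S$ as in Lemma \ref{dich}. If every
branch of $S$ meets $A$, attach the witnessing subtrees at the minimal nodes of
$A\cap S$. Assume, then, that $S\cap A=\emptyset$. For $t\in S$, apply Lemma
\ref{dich} to $S_t$ and the proper extensions of $t$ in $B_0$. The second
alternative would imply that $t\in A$. Thus, $S_t$ has a large subtree all of
whose branches meet $B_0$ strictly above $t$. Follow it up to its first such
nodes, and repeat from each of them. This gives a large subtree all of whose
branches meet $B_0$ infinitely often.

The same holds for finite partitions, and above any node. Let colorings $c_m$ of
$B$ be given. Shrink $T$ and $B$ so that $c_0$ is constant on $B$, and let $F_1$
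be the set of minimal nodes of $B\cap T$. Given $F_m$, shrink $T$ and $B$
strictly above each $u\in F_m$, so that $c_m$ is constant on the remaining
proper extensions of $u$ in $B$, and all branches still meet $B$ infinitely
often. Let $F_{m+1}$ consist of the minimal such extensions in the tree.

In the end we have a large subtree, each branch $b$ of which contains nodes
$u_j\in F_j$ for all $j\ge1$. For $j>m$ we have $c_m(u_j)=c_m(u_{m+1})$. Apply
Lemma \ref{thin} to the continuous colorings
$$b\mapsto(c_m(u_1),\dots,c_m(u_{m+1})),$$
with $w(m)=m+1$, and let $S$ be the resulting tree. Then $S\cap\bigcup_jF_j$ is
free, and $c_m$ takes at most $(m+1)^2$ values on it. Use Remark \ref{bounds}.
\end{proof}

\section{When the norms tend to infinity}\label{frame}

We now describe what the two posets have in common. Let $I_n=\{1,\dots,4^n\}$.
Assume that we are given a countable tree of \emph{nodes}, which are finite
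sequences of objects called \emph{blocks}. Assume that for each node $t$ of
length $n$ and each $L\sbst I_n$, certain nonempty sets of immediate successors
of $t$ are designated as \emph{$L$-systems} at $t$, and that:
\begin{itemize}
\item[(S1)] There is an $I_n$-system at $t$.
\item[(S2)] If $L'\sbst L$, then every $L$-system contains an $L'$-system.
\item[(S3)] For each $L$, the $L$-systems at $t$ admit thinning.
\end{itemize}
We identify a successor of $t$ with its last block.

\begin{defn}
A \emph{condition} is a tree $T$ of nodes for which there are sets
$L_t\sbst I_{|t|}$, for $t\in T$ extending the stem, such that:
\begin{enumerate}
\item The successor set of $t$ in $T$ is an $L_t$-system.
\item The \emph{norms} $|L_t|/2^{|t|}$ are at least $1$, and tend to infinity
along every branch of $T$.
\end{enumerate}
$T$ is \emph{$j$-wide} if the sets $L_t$ can be chosen with all norms at least
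$j$. The poset $\bbP$ consists of all conditions, ordered by inclusion, smaller
trees being stronger.
\end{defn}

By (S1) there are conditions, and clearly $|\bbP|\le\fc$. The stems of the
conditions in a generic filter form a branch through all of these conditions.
Its terms are the \emph{generic blocks}.

For each condition $T$ and each $j$, there are arbitrarily long nodes $t$ such
that $T_t$ is $j$-wide. Otherwise, we could build a branch with infinitely many
norms smaller than $j$. We apply the previous section with $\cH_t$ the family of
$L_t$-systems. Large subtrees of a condition are then conditions, with the same
norms. A \emph{front} is an antichain of nodes met by every branch.

\begin{lem}\label{front}
Let $T$ be $j$-wide, and $D\sbst\bbP$ be dense and open. There are a $j$-wide
$S\sbst T$ with the same stem, and a front $F$ of $S$ strictly above the stem,
such that for each $t\in F$, the condition $S_t$ is $(j+1)$-wide and belongs
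to $D$.
\end{lem}
\begin{proof}
Let $A$ be the set of nodes, strictly above the stem of $T$, which are stems of
$(j+1)$-wide members of $D$ contained in $T$. Every condition contained in $T$
intersects $A$. By Lemma \ref{dich}, there is a large subtree all of whose
branches meet $A$. Let $F$ be the set of its minimal nodes in $A$, and replace
the part above each $t\in F$ by a condition witnessing that $t\in A$.
\end{proof}

Given a condition and dense open sets $D_1,D_2,\dots$, apply Lemma \ref{front}
with $j=1$ and $D_1$, obtaining a front $F_1$. Above each node of $F_1$, apply
it with $j=2$ and $D_2$, obtaining altogether a front $F_2$, and so on. The
successor sets of the nodes below $F_j$ do not change after step $j$, and the
norms at and above $F_j$ remain at least $j+1$. Thus, the intersection $S$ of
the constructed trees is a condition. Each $F_j$ is a front of $S$, and
$S_t\in D_j$ for all $t\in F_j$. We refer to this construction as \emph{fusion}.

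\begin{prop}\label{proper}
$\bbP$ is proper and has the Laver property.
\end{prop}
\begin{proof}
Let $N$ be a countable elementary submodel of a large enough $H(\chi)$,
containing $\bbP$ and a given condition. Perform fusion with the dense open sets
in $N$, making each application of Lemma \ref{front} inside $N$. The conditions
placed at the nodes of $F_j$ in step $j$ belong to $D_j\cap N$, and they form a
predense set below $S$. Thus, $S$ is $N$-generic.

Let $\dot s$ be a name such that each $\dot s(m)$ is forced to lie in a given
finite set. By fusion, every condition has an extension $S$ with fronts whose
nodes decide the values $\dot s(m)$. These decisions define continuous colorings
$c_m$ of the branches of $S$. Any condition $S'\sbst S$ forces that $\dot s(m)$
is the $c_m$-color of some branch of $S'$. Apply Lemma \ref{thin} with
$w(m)=2^m$.
\end{proof}

The sets $I_n$ index $4^n$ options offered by block number $n$. The next lemma
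says that whatever options are selected later, some condition in the generic
filter keeps the selected ones out of the sets $L_t$.

\begin{lem}\label{avoid}
Let $G$ be $\bbP$-generic over $V$, and let $W$ have the Laver property over
$V[G]$. For each $s\in W\cap\prod_nI_n$, there are a condition $S\in G$ and a
choice of its sets $L_t$ in $V$, such that $s(|t|)\notin L_t$ for all nodes $t$
of the generic branch which extend the stem of $S$.
\end{lem}
\begin{proof}
There is $\Sigma\in V[G]$ such that $s(n)\in\Sigma(n)\sbst I_n$ and
$|\Sigma(n)|\le2^n$ for all $n$. Fix a name $\dot\Sigma$ for it, and argue by
density in $V$. As in the previous proof, every condition has an extension on
whose branches the values $\dot\Sigma(n)$ are given by continuous colorings
$c_n$. Moving to a higher stem, we may assume that this extension is $2$-wide.

Level by level, use Lemma \ref{thin} to make $c_n$ constant above each node $t$
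of length $n$, with value $\Sigma_t$ say. Each successor set is changed finitely
many times, and the sets $L_t$ stay the same. Using (S2), replace the successor
set of each $t$ by an $(L_t\sm\Sigma_t)$-system contained in it. The norms drop
by at most $1$, so the result is a condition $S$. For each of its nodes $t$, the
condition $S_t$ forces that $\dot\Sigma(|t|)=\Sigma_t$.
\end{proof}

\section{Covering the old reals}\label{slots}

In this section we prove Theorem \ref{first}. A \emph{block} number $n$ is a
sequence of $4^n$ slots, indexed by $I_n$, each starting at the last point of
the previous one. A node of length $n$ is a sequence of blocks numbered
$0,\dots,n-1$. The first block starts at $0$, and each of the others starts at
the last point of the previous block.

An \emph{$L$-system} at a node of length $n$ is a set of blocks obtained by
choosing the slots one after another, where slot $i$ ranges over a free set if
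$i\in L$, and over a rigid set if $i\notin L$. These sets may depend on the
slots already chosen.

(S1) holds since the set of all slots starting at a given point is free. (S2)
holds since free sets contain rigid ones. For (S3), view a system as the top
level of a tree of height $4^n$, continue this tree by single successors, and
apply Lemmas \ref{free} and \ref{thin}. Let $\bbP_1$ be the resulting poset.

A set $y\sbst\N$ \emph{passes} a slot $p_0<\dots<p_k$ if it intersects
$[p_j,p_{j+1})$ for all $j<k$. Let $K$ be the set of all $y$ such that, for all
but finitely many $n$, $y$ passes some slot of generic block number $n$. For
each $n_0$, the sets doing so for all $n\ge n_0$ are infinite, and form a closed
subset of $P(\N)$. Thus, $K$ is a $\sigma$-compact subset of $\roth$.

\begin{proof}[Proof of Theorem \ref{first}]
In view of Proposition \ref{proper}, only (1) and (2) remain.

(1) Let $x\in\roth\cap V$. In a tree witnessing that a set of slots is free,
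keep only the steps from a point $p$ to a point $p'$ such that $x$ intersects
$[p,p')$. This removes finitely many successors from each node. Thus, every free
set has a free subset all of whose slots are passed by $x$. Do this throughout a
given condition. The norms do not change. As the sets $L_t$ are nonempty, the
new condition forces that $x\in K$.

(2) Let $q\in\NN\cap V$. Removing the slots $p_0<\dots<p_k$ with $p_k<q(p_0)$
leaves a free set free, and a rigid set rigid. By density:
\begin{equation}\label{long}
\text{All but finitely many generic slots satisfy } p_k\ge q(p_0).
\end{equation}

Let $y\in K$. Choose $s\in\prod_nI_n$ in $W$ such that $y$ passes slot $s(n)$ of
generic block number $n$, for all but finitely many $n$. Take $S\in G$ as in
Lemma \ref{avoid}.

Work for a moment in $V$. By a \emph{situation} we mean a node $t$ of $S$,
followed by some slots of the next block, and by an initial segment of one more
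slot. Only finitely many situations end at a given point $p$. If the index of
the current slot is not in $L_t$, then this slot ranges over a rigid set, so the
situation determines the next point of the slot, if there is one. Thus, there is
an increasing $g\in V$, with $g(p)>p$ for all $p$, such that this next point is
always at most $g(p)$.

It follows that for all large $n$, the set $y$ passes a slot $p_0<\dots<p_k$ of
generic block number $n$ such that $p_{j+1}\le g(p_j)$ for all $j<k$. Assume that
$p_0\le u$ and $g(g(u))\le p_k$, and let $p_j$ be the first point of the slot
with $p_j\ge u$. Then $p_j\le g(u)<p_k$, and $p_{j+1}\le g(g(u))$. Therefore,
$y$ intersects $[u,g(g(u)))$.

Define $h\in V$ by $h(0)=0$ and $h(i+1)=g(g(h(i)))$. We have shown that $y$
intersects every interval $[h(i),h(i+1))$ contained in $[p_0,p_k)$. Let $f\in V$
be increasing, and let $i$ be minimal with $h(i)\ge p_0$. Then $i\le p_0$. By
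\eqref{long} with $q=h\circ f$, if $n$ is large then $h(f(i))\le p_k$, and thus
$[i,f(i))\sbst y/h$. As $i$ tends to infinity with $n$, we are done.
\end{proof}

\section{Meeting the thick families}\label{tracks}

We turn to Theorem \ref{second}. Now a \emph{block} number $n$ is a finite word
in the alphabet $I_n\cup\{0\}$, in which every letter occurs. A node of length
$n$ is a sequence of blocks numbered $0,\dots,n-1$. We write the blocks one after
another along $\N$, so that each occurrence of a letter has a \emph{position}
in $\N$. For $i\in I_n$, \emph{track} $i$ of block number $n$ is the set of
positions of the letter $i$ in this block.

The systems will be such that the tracks indexed by $L$ may have arbitrarily
long gaps, and the other tracks may not.

\subsection{Plays and strategies}
Fix $n$ and $L\sbst I_n$. A \emph{move} is a pair $(\pi,\lambda)$, where $\pi$
is an ordering of $L$ and $0\le\lambda\le|L|$. It is \emph{full} if
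$\lambda=|L|$. The \emph{letters} of this move are the first $\lambda$ elements
of $\pi$, together with all letters not in $L$, including $0$.

An \emph{$L$-play} is a finite sequence of moves in which the ordering $\pi$ may
change only immediately after a full move. A play is \emph{complete} if it is
empty or ends with a full move.

An \emph{$L$-strategy} is a map $\varphi$ from $L$-plays to words such that, for
each play $\sigma\cat\mu$, the word $\varphi(\sigma\cat\mu)$ is $\varphi(\sigma)$
followed by a word whose set of letters is exactly the set of letters of the
move $\mu$. We call the latter word the \emph{segment} of this move. The word
$\varphi(\emptyset)$, which is arbitrary, is the \emph{prefix}. The
\emph{$L$-systems} are the sets of the form
$$\{\varphi(\sigma):\sigma\text{ is a nonempty complete $L$-play}\},$$
where $\varphi$ is an $L$-strategy. (S1) is clear.

Let $L'\sbst L$. A \emph{simulation} is a map $e$ from $L'$-plays to $L$-plays
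which sends complete plays to complete plays, and such that $e(\sigma\cat\mu)$
is $e(\sigma)$ followed by moves whose letters, taken together, are exactly the
letters of $\mu$. If $\varphi$ is an $L$-strategy, then $\varphi\circ e$ is an
$L'$-strategy, and its system is contained in that of $\varphi$.

For (S2), fix an ordering $\pi_0$ of $L\sm L'$, and simulate each move
$(\pi,\lambda)$ by the move $(\pi_0\cat\pi,|L\sm L'|+\lambda)$.

\subsection{Thinning the systems}
Assume that some nodes of a tree are colored, and that every node has a colored
extension. A color is \emph{dense above} $t$ if every extension of $t$ has an
extension of this color. Every node has an extension above which some color is
dense, since otherwise we could eliminate the colors one by one.

The next lemma is an elementary relative of Carlson's theorem on variable words
\cite{Car}. It is simpler because the replacement of a term may depend on the
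preceding terms. We write $\lambda^{<\omega}$ for the set of finite sequences of
numbers smaller than $\lambda$.

\begin{lem}\label{pad}
Let $\lambda\ge1$, and let $d$ be a coloring of $\lambda^{<\omega}$. There are a
color $i$ and a map $e:\lambda^{<\omega}\to\lambda^{<\omega}$ such that:
\begin{enumerate}
\item $e(\emptyset)=\emptyset$, and $e(\tau\cat\nu)$ is $e(\tau)$ followed by a
nonempty sequence whose maximum is $\nu$.
\item Every $e(\tau)$ has an extension of color $i$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\lambda=1$, take the identity map and a color which occurs infinitely
often. Assume the lemma for $\lambda$, and let $d$ color
$(\lambda+1)^{<\omega}$. For each $\tau\in\lambda^{<\omega}$, choose an
extension $\tau^*$ of $\tau\cat\lambda$, and a color $d'(\tau)$ which is dense
above $\tau^*$. Let $i$ and $e'$ be provided by the induction hypothesis for
$d'$.

For $\tau\in\lambda^{<\omega}$, let $e(\tau)=e'(\tau)$. Choose an extension
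$\tau_1\in\lambda^{<\omega}$ of $e'(\tau)$ with $d'(\tau_1)=i$, and let
$e(\tau\cat\lambda)=\tau_1^*$. All terms after the first occurrence of $\lambda$
are simply copied. As $i$ is dense above $\tau_1^*$, (2) holds in all cases.
\end{proof}

\begin{lem}\label{homog}
Let $\sigma$ be an $L$-play, and $c$ be a coloring of the nonempty complete
$L$-plays. There is a simulation $e$, from $L$-plays to $L$-plays, which fixes
the plays not extending $\sigma$, sends extensions of $\sigma$ to extensions of
$\sigma$, and makes $c\circ e$ constant on the nonempty complete plays extending
$\sigma$. Here $\sigma$ counts as an extension of itself.
\end{lem}
\begin{proof}
Suppose that the simulation has reached a complete play above which a color $i$
is dense. We can then \emph{maintain} the color $i$: Copy each move, and after
each full move, continue to a complete play of color $i$. The added moves are
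allowed, since all letters are letters of a full move.

If $\sigma$ is complete, choose a complete extension of it above which some
color $i$ is dense. Let $e(\sigma)$ be a further extension of color $i$, and
maintain this color from then on.

Assume that $\sigma$ is not complete, and let $\pi$ be its current ordering.
Identify each $\tau\in|L|^{<\omega}$ with the sequence of non-full moves
$(\pi,\tau(0)),(\pi,\tau(1)),\dots$. For each such $\tau$, choose a complete play
$\tau^*$ extending $\sigma\cat\tau$, and a color $d(\tau)$ which is dense above
$\tau^*$. Apply Lemma \ref{pad} to $d$, obtaining $i$ and $e'$. Define
$$e(\sigma\cat\tau)=\sigma\cat e'(\tau).$$
When the first full move follows $\sigma\cat\tau$, extend $e'(\tau)$ to some
$\tau_1$ with $d(\tau_1)=i$. Continue to $\tau_1^*$, and then to a complete play
of color $i$. Maintain this color from then on.
\end{proof}

\begin{cor}
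The $L$-systems admit thinning.
\end{cor}
\begin{proof}
Let $c_0,c_1,\dots$ be colorings of the system of a strategy $\varphi_0$. Given
$\varphi_j$, apply Lemma \ref{homog} to the coloring $c_j\circ\varphi_j$ and each
play $\sigma$ of length $j$. The resulting simulations act on disjoint sets of
plays, so they combine into one simulation $e_j$, which fixes all plays of
length less than $j$. Let $\varphi_{j+1}=\varphi_j\circ e_j$.

The values $\varphi_j(\sigma)$ are the same for all $j>|\sigma|$. Call this value
$\varphi(\sigma)$. Then $\varphi$ is an $L$-strategy, and its system is contained
in the original one.

Let $\sigma$ be a nonempty complete play with $|\sigma|\ge j$. The simulations
$e_{j+1},e_{j+2},\dots$ fix the first $j$ moves of $\sigma$. Thus,
$\varphi(\sigma)=\varphi_{j+1}(\sigma')$ for some nonempty complete $\sigma'$
with the same first $j$ moves, and therefore $c_j(\varphi(\sigma))$ depends only
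on these moves. It follows that the number of values of $c_j$ on the new system
is at most the number of $L$-plays of length at most $j$. This number is finite,
does not depend on the colorings, and equals $1$ for $j=0$. Use Remark
\ref{bounds}.
\end{proof}

\subsection{The generic tracks}
Having verified (S1)--(S3), we let $\bbP_2$ be the resulting poset. Let $K$ be
the set of all $y\sbst\N$ such that, for all but finitely many $n$, $y$ contains
some track of generic block number $n$. Tracks are nonempty, so as before, $K$ is
a $\sigma$-compact subset of $\roth$.

Consider a condition $S$, and fix for each of its nodes $t$ an $L_t$-strategy
$\varphi_t$ whose system is the successor set of $t$. Let $a_t$ be the total
length of the blocks of $t$. For each $k$ there are only finitely many nodes $t$
with $a_t\le k$. There are also only finitely many pairs $(t,\sigma)$ with
$a_t+|\varphi_t(\sigma)|\le k$, since segments are nonempty and there are
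finitely many moves. Thus, there is an increasing $f\in V$, with $f(k)>k$ for
all $k$, such that:
\begin{equation}\label{step}
\begin{gathered}
\text{If a prefix or a segment of one of the strategies $\varphi_t$ begins at a}\\
\text{position $\le k$, then whatever follows it begins at a position $\le f(k)$.}
\end{gathered}
\end{equation}
We write $f^2$ and $f^3$ for the iterates of $f$.

\begin{proof}[Proof of Theorem \ref{second}]
Again, it remains to prove (1) and (2).

(1) Let $Z\in V$ be thick in $V$. Given a condition, extend it to a $2$-wide
condition $S$, and take $\varphi_t$ and $f$ as above. Choose $z\in Z$ such that
$[k,f^3(k))\sbst z$ for infinitely many $k$. Call a position $u$ \emph{safe} if
$[u,f^2(u))\sbst z$. If $[k,f^3(k))\sbst z$, then all positions in $[k,f(k)]$ are
safe. By \eqref{step}, if we keep making moves, then sooner or later the next
segment is due to begin at a safe position.

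For each node $t$, choose $i_t\in L_t$, and let $L'_t=L_t\sm\{i_t\}$. Simulate
$L'_t$-plays by $L_t$-plays as follows. The empty play is sent to itself. To
simulate a move $(\pi,\lambda)$, repeat the move $(i_t\cat\pi,0)$ until the
current position is safe, and then make the move $(i_t\cat\pi,\lambda+1)$.
Composing $\varphi_t$ with this simulation, we obtain an $L'_t$-system inside the
successor set of $t$. The norms drop by at most $1$, so these systems define a
condition $S'\sbst S$.

Consider the blocks along a branch of $S'$. The letter $i_t$ does not occur in
the segments of the moves $(i_t\cat\pi,0)$. Each of the other segments begins at
a safe position $u$, and lies in $[u,f(u))\sbst z$. Every block ends with such a
segment, so the prefix of the next block lies in $[u,f^2(u))\sbst z$. Thus, with
the possible exception of the first block after the stem, track $i_t$ of the
block following $t$ is contained in $z$. This shows that $S'$ forces that
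$z\in K$.

(2) Let $y\in K$. Choose $s\in\prod_nI_n$ in $W$ such that $y$ contains track
$s(n)$ of generic block number $n$, for all but finitely many $n$. Take $S\in G$
as in Lemma \ref{avoid}, and then $\varphi_t$ and $f$ in $V$ as above.

Beyond the stem of $S$, each generic block consists of a prefix and at least one
segment. If $t$ is the node preceding block number $n$, then $s(n)\notin L_t$,
so $s(n)$ is a letter of every move. Therefore, $y$ intersects all but finitely
many of the segments.

Let $k$ be large. By \eqref{step}, the prefix or segment containing $k$ ends by
$f(k)$, and the two pieces following it end by $f^3(k)$. At least one of these
two pieces is a segment. Thus, $y$ intersects $[k,f^3(k))$, and the function
defined by $h(0)=0$ and $h(n+1)=f^3(h(n))$ is a slalom for $y$ in $V$.
\end{proof}

\section{The Michael Space Problem for general spaces}\label{model}

We use the following standard facts. Assume the Continuum Hypothesis, and
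consider a countable support iteration of length $\omega_2$, in which every
iterand is forced to be proper, of cardinality at most $\fc$, and to have the
Laver property. Let $V_\alpha$ be the model obtained after $\alpha$ steps.
\begin{enumerate}
\item[(F1)] The iteration is proper and $\aleph_2$-c.c. The Continuum Hypothesis
holds in $V_\alpha$ for all $\alpha<\omega_2$, and $\fc\le\aleph_2$ in
$V_{\omega_2}$. If $\delta\le\omega_2$ has uncountable cofinality, then every
real of $V_\delta$ belongs to some $V_\alpha$ with $\alpha<\delta$
\cite{Abr,Sh}.
\item[(F2)] $V_{\omega_2}$ has the Laver property over each $V_\alpha$
\cite[Section 6.3]{BJ}.
\item[(F3)] For each $Z\sbst P(\N)$ in $V_{\omega_2}$, there is a club in
$\omega_2$ such that $Z\cap V_\delta\in V_\delta$ for all its members $\delta$ of
cofinality $\omega_1$; see the proof of \cite[Lemma 5.10]{BS}.
\end{enumerate}
The last fact holds because each $V_\alpha$ has only $\aleph_1$ reals, and by the
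chain condition, their membership in $Z$ is decided by a bounded part of the
iteration.

\begin{proof}[Proof of Theorem \ref{main}]
Start with a model of the Continuum Hypothesis. Partition the ordinals of
cofinality $\omega_1$ below $\omega_2$ into stationary sets $E_1$ and $E_2$.
Iterate with countable support, for $\omega_2$ steps, using $\bbP_1$ at the
stages in $E_1$, and $\bbP_2$ at all other stages. By the chain condition, $E_1$
and $E_2$ remain stationary. By (F2), Theorems \ref{first} and \ref{second} apply
at the respective stages $\delta$, with $V=V_\delta$ and $W=V_{\omega_2}$.

Work in $V_{\omega_2}$. Any $\aleph_1$ members of $\roth$ belong to some
$V_\delta$ with $\delta\in E_1$, and thus to a $\sigma$-compact subset of
$\roth$. Therefore, $\fb=\fc=\aleph_2$. By Lemma \ref{dict}, it suffices to show
that there is no Michael rank. Assume that $\rho$ is one.

\subsubsection*{Step 1} \emph{There is an increasing $h\in\NN$ such that all
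families}
$$Z_\xi=\{y/h:\rho(y)\ge\xi\},\qquad\xi<\omega_2,$$
\emph{are thick.}

The range of $\rho$ is unbounded. Thus, there is a club of ordinals $\delta$ such
that for each $\xi<\delta$, some $y\in V_\delta$ has $\rho(y)\ge\xi$. Let
$\delta\in E_1$ belong to this club, and let $K$ be the $\sigma$-compact set
added at stage $\delta$. By Theorem \ref{first}(1), the set $\rho[K]$ is not a
bounded subset of $\delta$. As $\rho$ is a Michael rank, there is
$y_\delta\in K$ with $\rho(y_\delta)\ge\delta$. Let $h_\delta\in V_\delta$ be
provided for $y_\delta$ by Theorem \ref{first}(2).

By (F1), $h_\delta\in V_\alpha$ for some $\alpha<\delta$. By Fodor's Lemma, the
same $\alpha$ works for stationarily many $\delta$. As $V_\alpha$ has only
$\aleph_1$ reals, there is $h$ such that $h_\delta=h$ for unboundedly many
$\delta$. Given $\xi<\omega_2$ and an increasing $f\in\NN$, take such a
$\delta\ge\xi$ with $f\in V_\delta$. Then $y_\delta/h\in Z_\xi$, and
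$[k,f(k))\sbst y_\delta/h$ for infinitely many $k$.

\subsubsection*{Step 2} \emph{There is no such $h$.}

Choose $\delta\in E_2$ such that $h\in V_\delta$, and:
\begin{enumerate}
\item[(a)] For each $\xi<\delta$, the family $Z_\xi\cap V_\delta$ belongs to
$V_\delta$, and is thick there.
\item[(b)] Every $y\in\roth$ having a slalom in $V_\delta$ satisfies
$\rho(y)<\delta$.
\end{enumerate}
Both requirements hold for all $\delta$ of cofinality $\omega_1$ in some club.
For (a), use (F3) and a diagonal intersection, and close under witnesses to
thickness. For (b), recall that the sets with a given slalom form a
$\sigma$-compact family, on which $\rho$ is therefore bounded below $\omega_2$,
and close under these bounds. By (F1), each closure involves only $\aleph_1$
functions at each stage, and every function in $V_\delta$ appears at an earlier
stage.

Let $K$ be the $\sigma$-compact set added at stage $\delta$, and consider the
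$\sigma$-compact set
$$K^*=\{y\in\roth: y/h\in K\}.$$
If $y\in K^*$, then $y/h$ has a slalom $g\in V_\delta$, by Theorem
\ref{second}(2). Then $h\circ g\in V_\delta$ is a slalom for $y$, and by (b),
$\rho(y)<\delta$. Thus, $\rho[K^*]\sbst\delta$.

On the other hand, by (a) and Theorem \ref{second}(1), $K$ intersects $Z_\xi$ for
each $\xi<\delta$. That is, for each $\xi<\delta$ there is $y\in K^*$ with
$\rho(y)\ge\xi$. Hence $\rho[K^*]$ is unbounded in $\delta$, whose cofinality is
$\omega_1$. This contradicts the definition of a Michael rank.
\end{proof}

Regular Lindel\"of spaces are normal, so in our model the product of a regular
Lindel\"of space with the irrationals is always normal. We also have the
following. A space is \emph{$K$-analytic} if it is the image of $\NN$ under a
compact-valued upper semicontinuous map.

\begin{cor}
It is consistent that all $K$-analytic spaces, and in particular all analytic
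sets of reals, are productively Lindel\"of.
\end{cor}
\begin{proof}
If $Y$ is $K$-analytic, then $X\x Y$ is the image of $X\x\NN$ under a
compact-valued upper semicontinuous map. Such maps preserve the Lindel\"of
property.
\end{proof}

\begin{cor}
The assertion that every productively Lindel\"of space has Menger's property is
independent of ZFC, even for sets of reals.
\end{cor}
\begin{proof}
The assertion holds whenever there is a Michael space \cite{RZ}. In our model,
$\NN$ is productively Lindel\"of, and it does not have Menger's property.
\end{proof}

\begin{rem}
The Laver property implies that no Cohen reals are added, so our model satisfies
$\cov(\cM)=\aleph_1<\fb=\fd=\fc=\aleph_2$. By the theorems of Lawrence and Moore,
these are the only possible values of $\cov(\cM)$, $\fb$, and $\fd$ in a model
with $\fc=\aleph_2$ and no Michael spaces.
\end{rem}

Our proof leaves the following questions unanswered.

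\begin{prob}
Is it consistent that there are no Michael spaces and $\fc>\aleph_2$?
\end{prob}

\begin{prob}
Is it consistent that every coanalytic set of reals is productively Lindel\"of?
\end{prob}

\end{document}
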